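\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{col}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\ini}{{\rm in}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\sD}{\mathsf D}

\begin{document}

\title[Counter-rotating perturbations of Couette flow]{Large-time resolution of counter-rotating perturbations of the Couette flow in the whole plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the large-time profiles of perturbations of the Couette flow in $\R^2$ whose vorticity is bounded, has a finite second moment, and has the sign opposite to that of the background. No smallness and no derivatives are required. For the Euler equations we prove that, at the scale $t\sqrt{\log t}$, every limit profile consists of point vortices and a vortex sheet whose strength is given by an explicit formula. If the vorticity is less than twice the shear rate, no vortex survives. The velocity then converges in $L^2$, at the optimal rate $(\log t)^{-1/2}$, to one universal sheet whose strength is Wigner's semicircle law. These estimates extend uniformly to small viscosity and give inviscid damping and enhanced dissipation for perturbations of size independent of the viscosity.
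\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the large-time behavior of perturbations of the Couette flow $(y,0)$ in $\R^2$, for the Euler and Navier--Stokes equations. Write the velocity as $(y,0)+u$, and put $z=(x,y)$ and $\om=\p_xu^2-\p_yu^1$. Then
\begin{equation}\label{eq:w}
\left\{\begin{array}{l}
\p_t\om+y\p_x\om+u\cdot\nabla\om=\nu\Delta\om,\qquad (t,z)\in\R^+\times\R^2,\\
u=\nabla^\perp\Delta^{-1}\om=(-\p_y,\p_x)\Delta^{-1}\om,\\
\om|_{t=0}=\om_\ini ,
\end{array}\right.
\end{equation}
where $\nu\geq0$. With this sign convention, which is opposite to the one in \cite{LLZ}, the Couette flow has vorticity $-1$. We consider \emph{counter-rotating} data:
\begin{equation}\label{data}
0\leq\om_\ini\leq A,\qquad \int_{\R^2}\om_\ini\,dz=2\pi,\qquad \int_{\R^2}|z|^2\om_\ini\,dz<\infty .
\end{equation}
The value $2\pi$ is only a normalization. The dilation $\om(t,\ell z)$ preserves $A$ and divides both the circulation and $\nu$ by $\ell^2$.

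\subsection{Backgrounds}
On $\mathbb T\times\R$, nonlinear inviscid damping near the Couette flow holds for small Gevrey perturbations \cite{BM}, uniformly in the viscosity \cite{BMV}. In Sobolev spaces, stability is known for perturbations of size $\nu^{1/3}$ \cite{MZ,WZ}.

On $\R^2$, Arbon and Bedrossian \cite{ArB} proved stability at size $\nu^{1/2}$ up to a logarithm. Li, Liu and Zhao \cite{LLZ} reached $\nu^{1/3+\delta}$ for Sobolev data with extra control of the low horizontal frequencies, and they pointed out that the inviscid problem on the plane was open. Liu, Zhang and Zhao \cite{LZZ} showed that large viscous perturbations approach the fundamental solution of the linearized equation, after a time that is a large power of $1/\nu$. None of these results on the plane describes a fixed perturbation when $\nu=0$.

The closest work to ours is that of Guo and Luo \cite{GL}, who discovered that the inviscid dynamics depends on the sign of the data. If $\om_\ini\leq0$, the vorticity stays confined and $u$ does not decay, however small the data. If \eqref{data} holds and $A$ is sufficiently small, then $\|u(t)\|_{L^p}\to0$ for $p>2$, and
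$$\int y^2\om\,dz\gtrsim\log t,\qquad \int x^2\om\,dz\gtrsim t^2\log t .$$
So even the solutions that damp do not follow the linearized flow. This leaves the following question.

\smallskip
{\it What is the asymptotic state of a counter-rotating perturbation? What happens for large data, and does the answer persist at small viscosity?}
\smallskip

For large data, coherent vortices must be part of the answer. For instance, the patch $6\cdot\one_E$ is steady when $E$ is a centered ellipse whose vertical axis is twice its horizontal axis \cite{MS,Kida}. One therefore expects a form of soliton resolution. In the half-plane without shear, a decomposition of certain rescaled limits into point masses was obtained in \cite{ILN}.

\subsection{Main results}
Put $L(t)=t\sqrt{2\log t}$, and let $\rho_t$ be the image of the probability measure $\om(t,z)dz/2\pi$ under the map $z\mapsto x/L(t)$. We write $W_2$ for the quadratic Wasserstein distance, and
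$$\sigma=\frac1\pi\sqrt{(2-X^2)_+}\,dX$$
for the semicircle law. Our main result applies to data of any size.

\begin{thm}\label{thm1}
Let $\nu=0$ and let $\om_\ini$ satisfy \eqref{data} with any $A<\infty$. There is a number $P\in[0,1]$ with the following properties.
\begin{itemize}
\item[(1)] Resolution: every sequence $t_n\to\infty$ has a subsequence along which $\rho_{t_n}$ converges in $W_2$. Each limit has the form
\begin{equation}\label{profile}
\rho=\sum_ip_i\delta_{a_i}+\frac1\pi\Big(2-X^2-\sum_i\frac{p_i^2}{(X-a_i)^2}\Big)_+^{1/2}dX,
\qquad \sum_ip_i^2=P,
\end{equation}
with at most countably many distinct points $a_i$, and satisfies the force balance
\begin{equation}\label{balance}
\iint_{X\neq X^*}\frac{\phi(X)-\phi(X^*)}{X-X^*}\,d\rho\,d\rho=2\int X\phi\,d\rho\qquad\text{for all }\phi\in C_c^\infty(\R).
\end{equation}
Moreover $(t^2\log t)^{-1}\int x^2\om\,dz\to2\pi(1-P)$. If $P=0$, then $\rho_t\to\sigma$.
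\item[(2)] Concentration: for every $\alpha\in(0,1)$, as $t\to\infty$,
$$\frac1t\int_t^{2t}\Big(\Big|\frac1{4\pi^2}\iint_{|z-z^*|\leq\tau^\alpha}\om(\tau,z)\om(\tau,z^*)\,dz\,dz^*-P\Big|
+\frac1{\log\tau}\int\Big(y-\frac x\tau\Big)^2\om(\tau,z)\,dz\Big)d\tau\to0 .$$
\end{itemize}
\end{thm}

By (2), at most times the vorticity lies along the line $y=x/t$, and each atom in \eqref{profile} is a single vortex of circulation $2\pi p_i$ concentrated at the scale $t^{o(1)}$. The remaining vorticity forms a sheet, whose strength is a semicircle with a hole around each vortex.

Below an explicit amplitude there are no vortices, and much more can be said. Let $U(t)$ be the velocity of the sheet on $\{y=0\}$ with circulation $2\pi$ and profile $\sigma$ dilated by $L(t)$. In the complex variable $z=x+iy$,
$$U^1-iU^2=\frac{-2i}{z+\sqrt{z^2-4t^2\log t}},$$
where the root behaves like $z$ at infinity. For $0<\nu\leq\frac13$ let $t_\nu>3$ solve $\nu t_\nu=\log t_\nu$. For $\nu=0$ put $t_\nu=\infty$.

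\begin{thm}\label{thm2}
Let $0\leq\nu\leq\frac13$ and let $\om_\ini$ satisfy \eqref{data} with $A<2$. The following estimates hold with a constant $C$ that depends only on $A$ and $\int|z|^2\om_\ini\,dz$.
\begin{itemize}
\item[(1)] Convergence: for $3\leq t\leq t_\nu$,
\begin{gather}
W_2(\rho_t,\sigma)^2\leq C\,\frac{1+\nu t}{\log t},\label{conv1}\\
\|u(t)-U(t)\|_{L^2(\R^2)}^2+\int\Big(y-\frac xt\Big)^2\om(t,z)\,dz\leq C\Big(\frac1{\log t}+\nu t\Big).\label{conv2}
\end{gather}
\item[(2)] Inviscid damping:
\begin{align}
\|u(t)\|_{L^\infty}&\leq C(\log t)^{-1/2}&&\text{for all }t\geq3,\label{damp1}\\
\int_0^t\|u(\tau)\|_{L^\infty}^6\,d\tau&\leq C(\log t)^{1/2}&&\text{for }3\leq t\leq t_\nu .\label{damp2}
\end{align}
\item[(3)] Enhanced dissipation: if $\nu>0$, then
\begin{equation}\label{enh}
\|\om(t)\|_{L^2}^2\leq C\,\frac{(\log t)^{1/4}}{\nu t^{3/2}}\qquad\text{for }3\leq t\leq\nu^{-1}.
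\end{equation}
\end{itemize}
\end{thm}

\begin{rmk}
The norm of $U(t)$ in $L^2(\{|z|\leq L(t)\})$ is a positive constant. So for $\nu=0$, estimate \eqref{conv2} identifies the leading term of $u$ in the energy norm. This term depends on the data only through the circulation.
\end{rmk}

\begin{rmk}
For $\nu=0$ the rate is attained whenever $\int y\,\om_\ini\,dz\neq0$. Indeed $\int x\,\om\,dz=\int(x+ty)\om_\ini\,dz$, so the mean of $\rho_t$ has exact order $(\log t)^{-1/2}$. This bounds $W_2(\rho_t,\sigma)$ from below. To bound $\|u-U\|_{L^2}$ from below, test ${\rm curl}(u-U)$ against $\phi(z/L)$, where $\phi\in C_c^\infty(\R^2)$ equals the first coordinate on the disc of radius $3$. By \eqref{conv1} and \eqref{conv2}, the vorticity outside that disc contributes only $O(1/\log t)$.
\end{rmk}

\begin{rmk}
In Theorem \ref{thm2} the size of the data does not depend on $\nu$, and the enstrophy is dissipated by the time $\nu^{-2/3}$, up to a logarithm. In this sense the threshold exponent is $0$ for counter-rotating data. The conclusion is weaker than the frequency-by-frequency decay on the time scale $\nu^{-1/3}$ proved in \cite{LLZ} for small data of either sign. At the time $t_\nu$, the diffusive length $\sqrt{\nu t^3}$ becomes comparable to $L(t)$.
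\end{rmk}

\begin{rmk}
Some bound on $A$ is necessary in Theorem \ref{thm2}, as the steady ellipse shows, and so is the sign condition, by \cite{GL}. We do not claim that the number $2$ is optimal. It enters only through Lemma \ref{lem:virial}. When $0<P<1$ in Theorem \ref{thm1}, we do not prove that the limit \eqref{profile} is independent of the sequence $t_n$. We also say nothing about the motion inside the vortices.
\end{rmk}

\subsection{Challenges and ideas}
The shear draws the vorticity into a thin, almost horizontal layer. In such a layer $u^2$ is close to the Hilbert transform of the horizontal density $\rho$, so a particle obeys $\ddot x=\int(x-x^*)^{-1}d\rho(x^*)$. This is a one-dimensional gas with logarithmic repulsion. If $R\ddot R=1$, $X=x/R$ and $ds=dt/R$, the model becomes
\begin{equation}\label{toy}
\frac{d^2X}{ds^2}+s\frac{dX}{ds}=\int\frac{d\rho(X^*)}{X-X^*}-X .
\end{equation}
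The friction grows with $s$. In the slow time $\log s$ one expects the mean-field equation of Dyson's Brownian motion, whose equilibrium is $\sigma$ \cite{RS}. Rescalings of this kind and their Lyapunov functionals come from Dolbeault and Rein \cite{DR}; see also \cite{CG}. The functional used in \cite{GL} corresponds to the choice $R=t$.

The model ignores pairs of particles whose separation is far from horizontal. These pairs form the vortices, and their contribution to the Lyapunov functional has the wrong sign. It can be absorbed when $A$ is small \cite{GL}, but not in general.

For $A<2$ we show that such pairs become algebraically rare. The tool is an interaction Morawetz estimate in the spirit of \cite{CKSTT}, related to the one-particle monotonicity formulas of \cite{GL}. We then differentiate the Wasserstein distance to $\sigma$ twice, as Carrillo, Choi and Tse \cite{CCT} did for damped Euler equations, and obtain the rate.

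For large $A$ the bound pairs persist, and we use three new observations. First, the internal virial of the vortices is nonnegative on average in time. We prove this by smoothing the density at an intermediate scale and averaging over all such scales. Second, together with the conservation of energy, this makes the rescaled second moment almost monotone, so the fraction $P$ of bound pairs has a limit. Third, the limit dynamics is Dyson's equation with the self-interaction of the atoms removed. We prove a Liouville theorem for it: an entire solution with constant $P$ is stationary.

\subsection{Outline of the paper and Notations}
Section \ref{sec2} collects the basic identities. Theorem \ref{thm2} is proved in Section \ref{sec3} and Theorem \ref{thm1} in Section \ref{sec4}. These two sections are independent.

\smallskip
\noindent{\bf Notations:} We write $a\lesssim b$ or $a=O(b)$ when the constant depends only on $A$, on $\int|z|^2\om_\ini\,dz$, and on any test function that has been fixed. We write $\|\cdot\|_p$ for the $L^p$ norm. For a random variable $g$, we denote by $g^*$ an independent copy, by $\E^*$ the expectation over the copy alone, and we put
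$$[g]=g-g^* .$$
The angle between $[z]$ and the $x$-axis is denoted by $\theta$.

\section{Basic identities}\label{sec2}

It is classical that \eqref{eq:w}--\eqref{data} has a unique global solution, that $0\leq\om\leq A$, and that $u$ is bounded, continuous and log-Lipschitz in $z$. Moreover $\om(t)/2\pi$ is the law of the solution of
$$dz=\big((y,0)+u(t,z)\big)dt+\sqrt{2\nu}\,dW_t$$
with initial law $\om_\ini/2\pi$, where $W$ is a planar Brownian motion. The Biot--Savart law reads $u(z)=\E^*\big([z]^\perp/|[z]|^2\big)$. Exchanging $z$ and $z^*$ gives, for integrable $g$,
\begin{equation}\label{sym}
\E(gu^1)=-\frac12\E\frac{[g][y]}{|[z]|^2},\qquad \E(gu^2)=\frac12\E\frac{[g][x]}{|[z]|^2}.
\end{equation}

\begin{lem}\label{lem:energy}
We have
\begin{equation}\label{energy}
\frac d{dt}\big(\E y^2-\E\log|[z]|\big)=2\nu-\frac\nu\pi\|\om\|_2^2 .
\end{equation}
For $t\leq t_\nu$, we have $\E y^2\lesssim\log(2+t)$ and $\E x^2\lesssim(1+t)^2\log(2+t)$.
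\end{lem}
\begin{proof}
By \eqref{sym}, $\frac d{dt}\E y^2=\E([x][y]/|[z]|^2)+2\nu$. Apply It\^o's formula to $\frac12\log(|[z]|^2+\epsilon^2)$ and let $\epsilon\to0$. The shear contributes $\E([x][y]/|[z]|^2)$ and the noise contributes $\frac\nu\pi\|\om\|_2^2$. The field $u$ contributes $2\E\big(u\cdot\E^*([z]/|[z]|^2)\big)=0$. This proves \eqref{energy}.

Since $u$ is bounded, $\E|z|^2\lesssim(1+t)^4$, and so $\E\log|[z]|\lesssim\log(2+t)$. Since $\om\leq A$, we also have $\E\log|[z]|\geq-C$. The bound on $\E y^2$ now follows from \eqref{energy}. Integrating the equation for $x$ gives the bound on $\E x^2$.
\end{proof}

\begin{lem}\label{lem:virial}
Let $0\leq f\leq A$, $m=\int f<\infty$, and $w=\nabla^\perp\Delta^{-1}f$. Then $\|w\|_\infty^2\leq Am/4\pi$. If $A<2$, $\kappa=1-\sqrt{A/2}$, and $K=\int(y-y_0)^2f<\infty$ for some $y_0\in\R$, then
\begin{equation}\label{virial}
K+\frac1{4\pi}\iint\cos2\theta\,f(z)f(z^*)\,dz\,dz^*\geq\kappa\Big(K+\frac{m^2}{4\pi}\Big).
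\end{equation}
\end{lem}
\begin{proof}
The first bound is the Ahlfors--Beurling inequality \cite{AB}. The positive superlevel sets of $x/|z|^2$ are discs with $0$ on their boundary, and the integral of $x/|z|^2$ over such a disc $D$ is $\sqrt{\pi|D|}$. The bathtub principle then bounds each component of $w$ by $\sqrt{Am/4\pi}$.

For distinct complex numbers, the cyclic sum of $(z_1-z_2)^{-1}(z_1-z_3)^{-1}$ vanishes. (Symmetrization over triples is familiar from \cite{Mel}.) Hence $\int(w^1-iw^2)^2f=0$, and
$$\int(w^1)^2f=\frac12\int|w|^2f\leq\frac{Am^2}{8\pi}.$$
As in \eqref{sym}, we get
$$\frac1{2\pi}\iint\sin^2\theta\,f(z)f(z^*)=-2\int(y-y_0)w^1f\leq2\sqrt{\frac{KAm^2}{8\pi}}\leq\sqrt{\frac A2}\Big(K+\frac{m^2}{4\pi}\Big).$$
Since $\cos2\theta=1-2\sin^2\theta$, this is \eqref{virial}.
\end{proof}

We now introduce the variables of \eqref{toy}:
$$t=\int_0^se^{\tau^2/2}d\tau,\qquad R=e^{s^2/2},\qquad X=\frac xR,\qquad v=y-sX,\qquad k=\E v^2 .$$
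Thus $dt=R\,ds$. An integration by parts shows that, as $s\to\infty$,
\begin{equation}\label{RL}
\frac Rt=s+O\Big(\frac1s\Big),\qquad s^2=2\log t+O(\log s),\qquad \frac R{L(t)}=1+O\Big(\frac{\log s}{s^2}\Big).
\end{equation}
By Lemma \ref{lem:energy}, for $s\geq1$ and $t\leq t_\nu$,
\begin{equation}\label{mom}
\E X^2\lesssim1,\qquad \E y^2+k\lesssim s^2 .
\end{equation}
With a Brownian motion $(W^1,W^2)$ in the time $s$,
\begin{equation}\label{sde}
\begin{aligned}
dX&=(v+u^1)\,ds+\sqrt{2\nu/R}\,dW^1,\\
dv&=(Ru^2-X-sv-su^1)\,ds+\sqrt{2\nu R}\,dW^2-s\sqrt{2\nu/R}\,dW^1 .
\end{aligned}
\end{equation}
We divide time into the intervals $J_j=[s_j,s_{j+1}]=\{2^j\leq R\leq2^{j+1}\}$, $j\geq1$. Here $s_j^2=2j\log2$, and $|J_j|$ is comparable to $1/s_j$.

\begin{lem}\label{lem:weak}
Let $B=B(s,X)$, and suppose that its $X$-derivatives $B'$ and $B''$ are bounded. Then $|\E(Bu^1)|\leq\|B'\|_\infty/R$. If $\nu=0$ and $s\geq1$, then
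\begin{equation}\label{weak}
\begin{aligned}
\frac d{ds}\E(Bv)={}&\E(v\,\p_sB)+\E\big(B'(v^2-\sin^2\theta)\big)+\frac12\E\frac{[B]}{[X]}\\
&-\E\big(B(sv+X)\big)+O\Big(\frac sR\big(\|B'\|_\infty+\|B''\|_\infty\big)\Big).
\end{aligned}
\end{equation}
\end{lem}
\begin{proof}
The first bound follows from \eqref{sym} and $|[X][y]|\leq|[z]|^2/R$. In view of \eqref{sde}, it remains to compute $\E(B'vu^1)$ and $\E(BRu^2)$. Since $[B'v]=B'[y]-sB'[X]+[B']v^*$, formula \eqref{sym} gives $\E(B'vu^1)=-\frac12\E(B'\sin^2\theta)$, up to the stated error. Also
$$\E(BRu^2)=\frac12\E\Big(\frac{[B]}{[X]}(1-\sin^2\theta)\Big),\qquad
\Big|\frac{[B]}{[X]}-B'\Big|\sin^2\theta\leq\|B''\|_\infty\frac{|[y]|}R .$$
We conclude by \eqref{mom}.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec3}

In this section $A<2$ and $t\leq t_\nu$. Let $\Lambda(\xi)=(1+e^{-\xi})^{-1}$. Then $\Lambda'=\Lambda(1-\Lambda)$ is an even, unimodal probability density, with $\Lambda'\leq\frac14$ and $|\Lambda''|\leq\Lambda'$.

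\subsection{An interaction Morawetz estimate}
For $r\geq1$ define
$$w_a(x)=\frac1r\Lambda'\Big(\frac{x-a}r\Big),\qquad \varrho_r(t,a)=\E w_a(x),\qquad m_r(t)=\sup_a\PP(|x-a|\leq r).$$

\begin{prop}\label{prop:mor}
There is $r_0=r_0(A)\geq1$ such that, uniformly for $r\geq r_0$ and $3\leq t\leq t_\nu$,
\begin{equation}\label{mor}
r\int_0^t\|\varrho_r(\tau)\|_3^3\,d\tau\lesssim\sqrt{\log t}.
\end{equation}
\end{prop}
\begin{proof}
Write $\varrho=\varrho_r$. Let $\varphi$ be the odd function with $\varphi'(x-x^*)=\int w_a(x)w_a(x^*)\,da$. Then $|\varphi|\leq\frac12$ and $|\varphi''|\leq\varphi'/r$. By Lemma \ref{lem:energy}, the quantity $\mathcal M=\frac12\E(\varphi([x])[y])$ is $O(\sqrt{\log(2+t)})$. Put
$$y_a=\frac{\E(w_ay)}{\varrho(a)},\qquad S(a)=\E\big(w_a(y-y_a)^2\big),\qquad \Phi(x)=\E^*\varphi(x-x^*).$$
We have $\frac12\E(w_aw_a^*[y][g])=\varrho(a)\E(w_a(y-y_a)g)$ for any $g$. Therefore It\^o's formula gives
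$$\frac{d\mathcal M}{dt}=\int\varrho(a)\Big(S(a)+\E\big(w_a(y-y_a)u^1\big)\Big)da+\E(\Phi u^2)+\nu\E\big(\varphi''([x])[y]\big).$$

Let $\underline w_a=\min(w_a,w_a^*)$. Since $\Phi'=\int\varrho(a)w_a\,da$ and $w_a$ is unimodal, \eqref{sym} gives
$$\E(\Phi u^2)\geq\frac12\int\varrho(a)\,\E(\underline w_a\cos^2\theta)\,da .$$
Next,
$$[w_a(y-y_a)]=\underline w_a[y]+(w_a-w_a^*)_+(y-y_a)-(w_a^*-w_a)_+(y^*-y_a),$$
and $(w_a-w_a^*)_+\leq w_a\min(1,|[x]|/r)$. Hence \eqref{sym} and the Cauchy--Schwarz inequality give
$$\E\big(w_a(y-y_a)u^1\big)\geq-\frac12\E(\underline w_a\sin^2\theta)-e_r\sqrt{\varrho S},
\qquad e_r=\sup_x\E^*\frac1{\max(r,|x-x^*|)} .$$
The viscous term is at most $\frac{2\nu}r\int\varrho\sqrt{\varrho S}\,da$ in absolute value.

Now apply \eqref{virial} to $f=\om\one_{\{w_a>\tau\}}$ with $y_0=y_a$, and integrate over $\tau>0$. Since $\underline w_a\geq4rw_aw_a^*$, we obtain
$$S+\frac12\E(\underline w_a\cos2\theta)\geq\kappa\Big(S+\frac12\E\underline w_a\Big)\geq\kappa(S+2r\varrho^2).$$
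Adding these estimates and using Young's inequality, we find
$$\frac{d\mathcal M}{dt}\geq2\kappa r\|\varrho\|_3^3-\frac1{4\kappa}\Big(e_r+\frac{2\nu}r\Big)^2\|\varrho\|_2^2 .$$
By H\"older's inequality,
\begin{equation}\label{er}
e_r\lesssim\big\|\varrho*(r+|\cdot|)^{-1}\big\|_\infty\lesssim r^{-1/3}\|\varrho\|_3,\qquad
\|\varrho\|_2^2\leq\|\varrho\|_3^{3/2},\qquad \|\varrho\|_3\leq r^{-2/3}.
\end{equation}
Thus $e_r^2\|\varrho\|_2^2\lesssim r^{-1}\|\varrho\|_3^3$, and $\frac{d\mathcal M}{dt}\geq\kappa r\|\varrho\|_3^3-C\nu^2$ for $r\geq r_0$. We integrate in time and note that $\nu^2t_\nu\lesssim1$ if $\nu>0$.
\end{proof}

\begin{col}\label{col:mor}
Estimates \eqref{damp2} and \eqref{enh} hold. Moreover, for $r\geq r_0$ and $3\leq t\leq t_\nu$,
\begin{equation}\label{mr}
\int_0^tm_r(\tau)^3\,d\tau\lesssim r\sqrt{\log t}.
\end{equation}
\end{col}
\begin{proof}
We have $\varrho_r\gtrsim m_r/r$ on an interval of length $r$. So $m_r^3\lesssim r^2\|\varrho_r\|_3^3$, and \eqref{mr} follows from \eqref{mor}.

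From now on take $r=r_0$ and $\varrho=\varrho_{r_0}$. To bound $u(z)$, apply Lemma \ref{lem:virial} to the vorticity in the strip $|x^*-x|\leq r_0$, and bound the rest by $e_{r_0}$. By \eqref{er}, $\|u\|_\infty\lesssim\sqrt{m_{r_0}}+e_{r_0}\lesssim\|\varrho\|_3^{1/2}$. This proves \eqref{damp2}.

Cut the plane into vertical strips $\Sigma_n$ of width $r_0$. Nash's inequality gives $\|\om\|_{L^2(\Sigma_n)}^2\lesssim\|\om\|_{L^1(\Sigma_n)}\|\om\|_{H^1(\Sigma_n)}$. Also $\sum_n\|\om\|_{L^1(\Sigma_n)}^2\lesssim\|\varrho\|_2^2\leq\|\varrho\|_3^{3/2}$. So $E=\|\om\|_2^2$ satisfies
$$E^2\lesssim\|\varrho\|_3^{3/2}\big(E+\|\nabla\om\|_2^2\big),\qquad \frac{dE}{dt}=-2\nu\|\nabla\om\|_2^2 .$$
Put $\epsilon=(\log t)^{1/4}t^{-1/2}$. By \eqref{mor}, $\|\varrho\|_3^{3/2}\lesssim\epsilon$ on a subset of $[0,t]$ of measure $t/2$. Either $E\lesssim\epsilon$ at some time in this set, or $\frac d{d\tau}E^{-1}\gtrsim\nu/\epsilon$ throughout it. Since $E$ is nonincreasing and $\nu t\leq1$, both cases give $E(t)\lesssim\epsilon/(\nu t)$. This is \eqref{enh}.
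\end{proof}

\subsection{Differential inequalities}
We work with $s\geq s_1$. Call a function $q(s)$ \emph{negligible} if
$$\int_{J_j\cap\{t\leq t_\nu\}}|q|\,ds\lesssim2^{-cj}$$
for some absolute constant $c>0$. This property is stable under multiplication by powers of $s$. We write $f\preceq g$ if $f\leq g+q$ with $q$ negligible, and $f\simeq g$ if $f-g$ is negligible.

Put $\delta=R^{-1/4}$. Since $ds=dt/R$, Corollary \ref{col:mor} and H\"older's inequality show that the following functions are negligible:
\begin{equation}\label{negl}
\|u\|_\infty,\qquad \delta^{-1}\|u\|_\infty^2,\qquad (m_{R^\gamma})^{1/2}\quad\text{for }\gamma\in\{\tfrac12,\tfrac78\}.
\end{equation}
So is $\E\sin^2\theta$, because it is at most $m_{\sqrt R}+R^{-1}\E[y]^2$.

Let $\zeta$ be independent of the process $z$, with distribution function $\Lambda$. Put $\tilde X=X+\delta\zeta$, and let $F(s,a)=\E\Lambda((a-X)/\delta)$ be its distribution function. Let $\Theta$ be the quantile function of $\sigma$, and put $T(s,a)=\Theta(F(s,a))$. Then $T=T(s,\tilde X)$ has law $\sigma$. By concavity, $\delta F_a\leq F(1-F)$ and $\delta^2|F_{aa}|\leq F(1-F)$. Also $\Theta'(F)\lesssim(F(1-F))^{-1/3}$ and $|\Theta''(F)|\lesssim(F(1-F))^{-4/3}$. Therefore
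$$0\leq T_a\lesssim\delta^{-1},\qquad |T_{aa}|+\Theta'(F)|F_{aa}|\lesssim\delta^{-2}.$$
The drift of $\tilde X$ is $V=v+u^1+\dot\delta\zeta$, where $\dot\delta=-s\delta/4$. With $\bar V=\E(V\,|\,\tilde X)$, we have $\p_sF=-F_a\bar V+\frac\nu RF_{aa}$. Hence
\begin{equation}\label{dT}
dT=\big(T_a(V-\bar V)+O(R^{-1/2})\big)ds+T_a\sqrt{2\nu/R}\,dW^1 .
\end{equation}

Put $Z=z/R$, and define
\begin{gather*}
\cP=\frac12\big(\E X^2-\E\log|[Z]|\big)-\frac12\big(\E T^2-\E\log|[T]|\big),\qquad \cE=\frac k2+\cP,\\
h=\frac12\E(\tilde X-T)^2,\qquad N=\E\big((\tilde X-T)v\big).
\end{gather*}
The second bracket in $\cP$ is a constant. Let $U_\ell$ be the velocity of the semicircular sheet with $\ell$ in place of $L(t)$. In complex notation,
$$U_\ell^1-iU_\ell^2=-\frac i\ell\,G_\sigma\Big(\frac z\ell\Big),\qquad G_\sigma(Z)=\int\frac{d\sigma(X)}{Z-X}=Z-\sqrt{Z^2-2}.$$

\begin{lem}\label{lem:coer}
For all $s\geq s_1$, we have $\cP\geq\frac1{4\pi}\|u-U_R\|_2^2-Cs/R$.
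\end{lem}
\begin{proof}
Let $\Xi(Z)=\frac12X^2-\int\log|Z-X'|\,d\sigma(X')$. The logarithmic energy of the difference between the law of $Z$ and $\sigma$ equals $\frac1{2\pi}\|u-U_R\|_2^2$. Expanding it gives
$$\cP=\frac1{4\pi}\|u-U_R\|_2^2+\E\,\Xi(Z)-\int\Xi\,d\sigma .$$
On the real axis, $\p_X\Xi={\rm sgn}(X)\sqrt{(X^2-2)_+}$. So there $\Xi$ takes its minimum exactly on the support of $\sigma$. The vertical derivative of $\Xi$ is bounded by $\sup|G_\sigma|$, and $\E|y|/R\lesssim s/R$.
\end{proof}

\begin{prop}\label{prop:ode}
We have
\begin{equation}\label{odes}
\frac{d\cE}{ds}\preceq-sk+\nu R,\qquad \frac{dh}{ds}\simeq N,\qquad \frac{dN}{ds}\preceq k-sN-\cP-h,\qquad h\preceq\cP .
\end{equation}
\end{prop}
\begin{proof}
\emph{Step 1: the energy.} Up to a constant,
$$\cE=\frac12\big(\E y^2-\E\log|[z]|\big)-s\E(Xy)+\frac{s^2+1}2\E X^2+\frac{s^2}4 .$$
By \eqref{sym} and \eqref{sde},
$$\frac d{ds}\E(Xy)=\E(vy)+\frac12\E\cos2\theta,\qquad \frac d{ds}\E X^2=2\E(Xv)+O(1/R).$$
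Using \eqref{energy} and $y=v+sX$, we get
$$\frac{d\cE}{ds}\leq-sk+s\E\sin^2\theta+\nu R+O(s^2/R).$$
This is the first relation.

\emph{Step 2: the derivatives of $h$ and $N$.} We use \eqref{sde} and \eqref{dT}. All terms that contain $\nu$ are $O(sR^{-1/2})$. The variable $V-\bar V$ is orthogonal to every function of $\tilde X$. Hence $\frac{dh}{ds}\simeq\E((\tilde X-T)V)\simeq N$. Likewise,
$$\frac{dN}{ds}\simeq k-\E\big(T_a(V-\bar V)v\big)-sN+\E\big((\tilde X-T)(Ru^2-\tilde X)\big).$$
Writing $v=V-(u^1+\dot\delta\zeta)$ and completing the square, we get
$$\E\big(T_a(V-\bar V)v\big)\geq-\frac14\E\big(T_a(u^1+\dot\delta\zeta)^2\big)\geq-C\delta^{-1}\|u\|_\infty^2-Cs^2\delta .$$
The right-hand side is negligible. Next,
$$\E(\tilde XRu^2)=\E(xu^2)\leq\frac12,\qquad \E\big((\tilde X-T)\tilde X\big)\simeq\frac12\E X^2-\frac12\E T^2+h .$$
The third relation in \eqref{odes} therefore follows from
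\begin{equation}\label{convex}
1+\E\log|[T]|-\E\log|[Z]|\preceq2\E(TRu^2)=\E\frac{[T][X]}{|[Z]|^2}.
\end{equation}

\emph{Step 3: proof of \eqref{convex}.} Consider the events
$$\Omega_0=\{|[X]|>\delta^{1/2},\ |[y]|\leq R\delta\},\qquad \Omega=\Omega_0\cap\{|[\zeta]|\leq\delta^{-1/4}\}.$$
The function $\E(T\,|\,z)$ is nondecreasing in $X$, and $\Omega_0$ depends only on $z$ and $z^*$. So restricting the last expectation in \eqref{convex} to $\Omega_0$ can only decrease it. On $\Omega_0$ we have $|[Z]|\geq\delta^{1/2}$ and $|[X]|/|[Z]|=1+O(\delta)$. On $\Omega$, the differences $[T]$ and $[X]$ have the same sign. The probability of $\Omega_0\setminus\Omega$ is exponentially small in $\delta^{-1/4}$. Using $a\geq1+\log a$, we find
$$\E\frac{[T][X]}{|[Z]|^2}+C\delta^{1/2}\geq\E\Big(\one_\Omega\frac{|[T]|}{|[Z]|}\Big)\geq\E\Big(\one_\Omega\big(1+\log|[T]|-\log|[Z]|\big)\Big).$$
The variables $\log|[T]|$, $\log|[Z]|$ and $\log|[\tilde X]|$ have $L^2$ norms $O(s^2)$. This follows from \eqref{mom}, from $\om\leq A$, and from $F_a\leq\delta^{-1}$. By \eqref{negl}, $\PP(\Omega^c)^{1/2}$ is negligible. The Cauchy--Schwarz inequality thus allows us to remove $\one_\Omega$, which proves \eqref{convex}.

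\emph{Step 4: the last relation.} On $\Omega$ we have $|[\tilde X]|/|[Z]|=1+O(\delta^{1/4})$. As in Step 3, this gives $\E\log|[\tilde X]|\simeq\E\log|[Z]|$. It remains to use the free transport inequality of Biane and Voiculescu \cite{BV}, whose proof here is short. By monotone convergence,
$$\frac12\E\frac{[\tilde X]}{[T]}=\lim_{\epsilon\to0}\E\big(\tilde X\,{\rm Re}\,G_\sigma(T+i\epsilon)\big)=\E(\tilde XT).$$
Since $-\log a\geq1-a$ and $\E T^2=\frac12$, it follows that
$$\frac12\big(\E\tilde X^2-\E T^2\big)-\frac12\E\log\frac{[\tilde X]}{[T]}\geq\frac12\big(\E\tilde X^2+\E T^2\big)-\E(\tilde XT)=h .$$
The left-hand side is $\simeq\cP$.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Put $\cL=N+sh+\frac2s\cE$. Since $|N|\leq\sqrt{2hk}$, Lemma \ref{lem:coer} and the relation $h\preceq\cP$ give
\begin{equation}\label{Lbounds}
\cL\geq\frac s4h-\frac CR,\qquad
\cL\leq\Big(s+\frac1s\Big)h+\Big(\frac s2+\frac1s\Big)k+\frac2s\cP\preceq(s+3)(k+\cP).
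\end{equation}
By \eqref{odes} and Lemma \ref{lem:coer},
\begin{equation}\label{Lprime}
\frac{d\cL}{ds}\preceq-(k+\cP)+\frac{2\nu R}s .
\end{equation}
Hence $\frac d{ds}\big((s+3)\cL\big)\preceq8\nu R$. Since $\cL(s_1)\lesssim1$ and $R\,ds=dt$, we obtain
\begin{equation}\label{hbound}
\cL\leq C\,\frac{1+\nu t}s,\qquad h\lesssim\frac{1+\nu t}{s^2}.
\end{equation}
For $s\geq2s_1$, integrate \eqref{Lprime} over $[s/2,s]$. This gives $\int_{s/2}^s\cE\leq C(1+\nu t)/s$. The first relation in \eqref{odes} gives $\cE(s)\leq\cE(s')+\nu t+Ce^{-cs^2}$ for every $s'\in[s/2,s]$. Averaging in $s'$, we get
\begin{equation}\label{Ebound}
\cE(s)\leq C(s^{-2}+\nu t).
\end{equation}
For $s_1\leq s\leq2s_1$ this bound is trivial.

It remains to replace $R$ by $L(t)$, using \eqref{RL}. We have $W_2(\rho_t,\sigma)\leq\sqrt{2h}+C\delta+C|R/L-1|$, so \eqref{hbound} gives \eqref{conv1}. The function $(ZG_\sigma)'$ has inverse square root singularities at $\pm\sqrt2$ and is $O(|Z|^{-3})$ at infinity, so it lies in $L^2(\R^2)$. Hence $\|\ell\p_\ell U_\ell\|_2$ is a finite constant, and $\|U_R-U\|_2\lesssim|\log(R/L)|\lesssim1/s$. Also $y-x/t=v+O(|X|/s)$. So \eqref{Ebound} and Lemma \ref{lem:coer} give \eqref{conv2}.

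By Corollary \ref{col:mor}, only \eqref{damp1} is left. Suppose first that $\nu t^{4/3}\leq1$, so that $\|u-U\|_2^2\lesssim1/\log t$. Given $z_0$, choose $0\leq\phi\leq1$ equal to $1$ on $B(z_0,t^{1/4})$ and supported in $B(z_0,t^{1/2})$, with $\|\nabla\phi\|_2^2\lesssim1/\log t$. Then
$$\int\phi\,\om\,dz\leq\|u-U\|_2\|\nabla\phi\|_2+Ct^{-1/2}\lesssim\frac1{\log t}.$$
By Lemma \ref{lem:virial}, $|u(z_0)|\lesssim(\log t)^{-1/2}+t^{-1/4}$.

Suppose next that $t\geq\nu^{-3/4}$. Then \eqref{enh} and the monotonicity of the enstrophy give $\|\om\|_2^2\lesssim\nu^{1/9}$. Nash's inequality on $\R^2$ gives $\|\om\|_2^2\lesssim(\nu t)^{-1}$. Together these yield $\|\om\|_2^2\lesssim t^{-1/10}$. Since $\|u\|_\infty\lesssim\|\om\|_1^{1/4}\|\om\|_3^{3/4}\lesssim\|\om\|_2^{1/2}$, estimate \eqref{damp1} follows. \qed

\section{Proof of Theorem \ref{thm1}}\label{sec4}

In this section $\nu=0$ and $A$ is arbitrary. We measure how strongly a pair of particles is bound by
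\begin{equation}\label{chi}
\chi=\frac1{\log R}\int_{1/R}^1\one_{\{|[X]|\leq\delta\}}\frac{d\delta}\delta=\int_0^1\one_{\{|[x]|\leq R^\alpha\}}\,d\alpha .
\end{equation}
The \emph{internal virial} is the linear functional
$$\sD(\psi)=\E\Big(\psi(X)\big(v^2-\sin^2\theta+\tfrac12\chi\big)\Big).$$
We write $C_b^1$ for the bounded $C^1$ functions on $\R$ with bounded derivative.

\subsection{Positivity of the internal virial}

\begin{prop}\label{prop:pos}
If $0\leq\psi\in C_b^1$, then $\int_{J_j}\sD(\psi)\,ds\geq-C|J_j|s_j^{-1/4}$.
\end{prop}
\begin{proof}
Since $\sD(\psi)\geq-\|\psi\|_\infty$, we may assume that $j$ is large. Put $\eta=1/s_j$ and fix
\begin{equation}\label{scales}
2^{-j}s_j^5\leq\delta\leq s_j^{-5}.
\end{equation}
On $J_j$ we then have $\delta\lesssim s^{-5}$ and $R\delta\gtrsim s^5$. For $a\in\R$, let $\xi=(a-X)/\delta$ and $w=e^{-\xi^2/2}$. Let $\gamma_\delta$ be the centered Gaussian density of variance $\delta^2$. Define
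$$m(s,a)=\E w,\qquad \beta=-\delta^2\p_a\log(m+\eta),\qquad B=\gamma_\delta*(\psi\beta),\qquad \Psi=\gamma_\delta*\beta' .$$
Near an isolated vortex, $\beta(a)$ is the displacement of $a$ from its center. The usual variance formula for Gaussian mixtures gives
\begin{equation}\label{beta}
1-\beta'=\frac\eta{m+\eta}+\frac{\eta\,\E(\xi^2w)+\frac12\E([\xi]^2ww^*)}{(m+\eta)^2}\geq0 .
\end{equation}
Thus $\Psi\leq1$. Since $|\p_a^nm|\lesssim\delta^{-n}$ for $n=1,2$, we also have
$$|B|\lesssim\delta s,\qquad |\Psi|+|B'|+\delta|B''|\lesssim s^2,\qquad B'=\psi\Psi+O(\delta s^2).$$
We apply \eqref{weak} to this $B$. By \eqref{mom}, the second line of \eqref{weak} is $O(1/s)$, and $|\E(Bv)|\lesssim|J_j|/s$. We estimate the three remaining terms from above, using the quantity
$$\vartheta(\delta)=\E\min\Big(\frac{|[X]|}\delta,\frac\delta{|[X]|}\Big),\qquad\text{for which}\quad\int_0^\infty\vartheta(\delta)\frac{d\delta}\delta=2 .$$

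\begin{itemize}\item The term $\E(v\,\p_sB)$.\end{itemize}
Let $I_0=\E(wv)$ and $I_1=\E(wu^1)$, which are functions of $a$. Then $\p_sm=-(I_0+I_1)'$. Integrating by parts,
$$\E(v\,\p_sB)=-\frac\delta{\sqrt{2\pi}}\int\frac{(I_0'+I_1')(\psi I_0'+\psi'I_0)}{m+\eta}\,da .$$
Minkowski's inequality gives $\|I_0\|_2\lesssim\delta^{1/2}s$ and $\|I_0'\|_2\lesssim\delta^{-1/2}s$. Together with \eqref{sym}, it also gives $\|I_1'\|_2\lesssim\delta^{-3/2}R^{-1}$. Since $-(I_0'+I_1')I_0'\leq\frac14(I_1')^2$ and $\psi\geq0$, we conclude that
$$\E(v\,\p_sB)\leq Cs(R\delta)^{-2}+C\delta s^3\leq C/s .$$

\begin{itemize}\item The term $\E([B]/[X])$.\end{itemize}
If $|[X]|\leq\delta$, then $[B]/[X]\leq\psi(X)+C\delta s^2$, because $\Psi\leq1$. Otherwise $|[B]/[X]|\lesssim s\delta/|[X]|$. Hence
$$\E\frac{[B]}{[X]}\leq\E\big(\psi\one_{\{|[X]|\leq\delta\}}\big)+Cs\vartheta(\delta)+C/s .$$

\begin{itemize}\item The term $\E(B'(v^2-\sin^2\theta))$.\end{itemize}
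We use $\Psi\leq1$ and $\sin^2\theta\leq\one_{\{|[X]|\leq\delta\}}+[y]^2(R\delta)^{-2}$. With $n(X)=\E^*\one_{\{|X-X^*|\leq\delta\}}$, this gives
$$\E\big(B'(v^2-\sin^2\theta)\big)\leq\E\big(\psi(v^2-\sin^2\theta)\big)+C\,\E\big((1-\Psi(X))n(X)\big)+C/s .$$
The middle expectation equals $\int(1-\beta'(a))\,\E\big(\gamma_\delta(a-X)n(X)\big)da$. By Jensen's inequality, $\E(\xi^2w)\lesssim\E w^{3/4}\leq m^{3/4}$. So \eqref{beta} gives
\begin{equation}\label{beta2}
1-\beta'\lesssim\frac{\eta^{3/4}}{m+\eta}+\frac{\E([\xi]^2ww^*)}{(m+\eta)^2}.
\end{equation}
For every $X$ we have $m(a)\geq n(X)e^{-(|\xi|+1)^2/2}$. Therefore $n(X)/(m+\eta)\leq\eta^{-1/2}e^{(|\xi|+1)^2/4}$, and the first term in \eqref{beta2} contributes $O(\eta^{1/4})$. For the second term we use $\E(\gamma_\delta(a-X)n(X))\leq m/\delta$. Its contribution is at most a constant times
$$\frac1{\eta\delta}\int\E([\xi]^2ww^*)\,da\lesssim s\,\E\Big(\frac{[X]^2}{\delta^2}e^{-[X]^2/4\delta^2}\Big)\lesssim s\vartheta(\delta).$$

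Combining the three estimates, we get
$$\frac d{ds}\E(Bv)\leq\E\Big(\psi\big(v^2-\sin^2\theta+\tfrac12\one_{\{|[X]|\leq\delta\}}\big)\Big)+Cs^{-1/4}+Cs\vartheta(\delta).$$
Integrate over $J_j$, and average over the range \eqref{scales} with respect to $d\delta/\delta$. This range has logarithmic length $s^2/2+O(\log s)$. So the average of $s\vartheta$ is $O(1/s)$, and by \eqref{chi} the average of the indicator is $\chi+O(s^{-2}\log s)$. The proposition follows.
\end{proof}

\subsection{Monotonicity and the limit equation}
We say that $q(s)\to0$ \emph{in the mean} if $|J_j|^{-1}\int_{J_j}|q|\,ds\to0$.

\begin{prop}\label{prop:mono}
For every $\psi\in C_b^1$, the improper integral $\int^\infty\sD(\psi)\,ds/s$ converges. Moreover,
\begin{equation}\label{ksmall}
\int_{J_j}(1+k)\frac{ds}s\to0,\qquad \int_{J_j}\sqrt k\,ds\to0,\qquad \frac k{s^2}\to0\ \text{ in the mean}.
\end{equation}
There is $P\in[0,1]$ such that $\E X^2\to\frac12(1-P)$, and $\E\chi\to P$ in the mean.
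\end{prop}
\begin{proof}
Let $f=\frac12\E X^2$ and $g=\E(Xv)$. Then $f\lesssim1$ and $|g|\lesssim\sqrt k\lesssim s$. By Lemma \ref{lem:weak},
$$\frac{df}{ds}=g+O\Big(\frac1R\Big),\qquad \frac{dg}{ds}=\sD(1)+\frac{1-\E\chi}2-2f-sg+O\Big(\frac sR\Big).$$
By \eqref{chi}, $(1-\chi)\log R=\min(\log^+|[x]|,\log R)$. Hence
$$-\log^-|[z]|\leq\log|[z]|-(1-\chi)\log R\leq\log^+|[X]|+\log(1+|[y]|).$$
So, for $s\geq2$, the conservation of energy \eqref{energy} gives $\E y^2=\frac{s^2}2(1-\E\chi)+O(\log s)$. Since $\E y^2=k+2sg+2s^2f$, this reads
\begin{equation}\label{enchi}
\frac{1-\E\chi}2-2f=\frac k{s^2}+\frac{2g}s+O\Big(\frac{\log s}{s^2}\Big).
\end{equation}
Therefore the bounded function $H=(1-s^{-2})f+g/s$ satisfies
\begin{equation}\label{Hprime}
\frac{dH}{ds}=\frac{\sD(1)}s+\frac k{s^3}+O\Big(\frac{\log s}{s^3}\Big).
\end{equation}

Put $d_j(\psi)=\int_{J_j}\sD(\psi)\,ds/s$. Let $\psi\geq0$. Then $\sD(\psi)\geq-\|\psi\|_\infty$, and $s/s_j=1+O(s_j^{-2})$ on $J_j$. So Proposition \ref{prop:pos} gives $d_j(\psi)\geq-Cj^{-9/8}$. By \eqref{Hprime}, the partial sums of $d_j(1)$ are bounded above. Hence $\sum|d_j(1)|<\infty$. For general $\psi$, apply the lower bound to $\|\psi\|_\infty\pm\psi$ to get $\sum|d_j(\psi)|<\infty$.

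Since $k\leq\sD(1)+1$, the first limit in \eqref{ksmall} holds. The other two follow from it, because $|J_j|$ is comparable to $1/s_j$. Since $|\sD(\psi)|\lesssim1+k$, the integral of $\sD(\psi)/s$ over a subinterval of $J_j$ tends to $0$ uniformly. So the improper integrals converge.

Now \eqref{Hprime} shows that $H$ has a limit, which we write as $\frac14(1-P)$. By \eqref{ksmall}, the oscillation of $f$ on $J_j$ tends to $0$, and $g/s\to0$ in the mean. Hence $f\to\frac14(1-P)$. Finally, \eqref{enchi} gives $\E\chi\to P$ in the mean, and so $P\in[0,1]$.
\end{proof}

For a probability measure $\mu$ on $\R$, put $\hat\mu=\sum_a\mu(\{a\})^2\delta_a$. The quotient $[\phi']/[X]$ is understood as $\phi''(X)$ when $[X]=0$.

\begin{prop}\label{prop:limit}
Let $S_n\to\infty$. Along a subsequence, the law of $X$ at the time $s=S_ne^\lambda$ converges weakly, for every $\lambda\in\R$, to a weakly continuous family of probability measures $\mu_\lambda$ with bounded second moments. There is a measurable family of measures $\varpi_\lambda$ such that
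\begin{equation}\label{constraint}
0\leq\varpi_\lambda\leq\hat\mu_\lambda,\qquad \varpi_\lambda(\R)=P\qquad\text{for a.e. }\lambda,
\end{equation}
and such that, for every $\phi\in C_c^\infty(\R)$,
\begin{equation}\label{dyson}
\frac d{d\lambda}\int\phi\,d\mu_\lambda=\frac12\iint\frac{[\phi']}{[X]}\,d\mu_\lambda d\mu_\lambda-\frac12\int\phi''\,d\varpi_\lambda-\int X\phi'\,d\mu_\lambda .
\end{equation}
\end{prop}
\begin{proof}
Lemma \ref{lem:weak} with $B=\phi'$ gives
\begin{align*}
\frac d{ds}\Big(\E\phi+\frac{\E(\phi'v)}s\Big)={}&\frac1s\Big(\frac12\E\frac{[\phi']}{[X]}-\frac12\E(\chi\phi'')-\E(X\phi')\Big)\\
&+\frac{\sD(\phi'')}s-\frac{\E(\phi'v)}{s^2}+O\Big(\frac1R\Big).
\end{align*}
By Proposition \ref{prop:mono}, the integral of the second line over $[S_ne^{\lambda_1},S_ne^{\lambda_2}]$ tends to $0$, locally uniformly in $\lambda_1$ and $\lambda_2$.

By \eqref{ksmall}, the oscillation of $\E\phi$ on $J_j$ tends to $0$. So does the integral over $J_j$ of the absolute value of the right-hand side. Hence the oscillation of $\E(\phi'v)/s$ on $J_j$ tends to $0$. This function also tends to $0$ in the mean, so it tends to $0$ pointwise.

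Thus $\E\phi$ is uniformly Lipschitz in $\lambda$, up to an error $o(1)$. The laws are tight by \eqref{mom}, and the Arzel\`a--Ascoli argument gives $\mu_\lambda$.

The measures $\psi\mapsto\E(\chi\psi(X))$ are dominated by the laws of $X$. After multiplication by $d\lambda$, they converge along a further subsequence to $\varpi_\lambda d\lambda$. We have $\varpi_\lambda(\R)=P$ for a.e. $\lambda$, because $\E\chi\to P$ in the mean. Passing to the limit gives \eqref{dyson}. Finally, $\chi\leq\one_{\{|[X]|\leq\epsilon\}}+\log(1/\epsilon)/\log R$ for every $\epsilon\in(0,1)$. Letting $n\to\infty$ and then $\epsilon\to0$, we get $\varpi_\lambda\leq\hat\mu_\lambda$.
\end{proof}

\subsection{A Liouville theorem}

\begin{prop}\label{prop:liou}
Let $(\mu_\lambda)_{\lambda\in\R}$ be weakly continuous with bounded second moments, and suppose that \eqref{constraint} and \eqref{dyson} hold. Then $\mu_\lambda$ is independent of $\lambda$ and has second moment $\frac12(1-P)$. It has the form \eqref{profile} and satisfies \eqref{balance}.
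\end{prop}
\begin{proof}
In this proof, $X=X(\lambda,q)$ is the quantile function of $\mu_\lambda$, and $\E$ denotes integration over $q\in(0,1)$ and its copies. By truncation, \eqref{dyson} holds for all smooth $\phi$ with $\phi''$ bounded. The choice $\phi=X^2$ gives $\frac d{d\lambda}\E X^2=1-P-2\E X^2$. The only solution that is bounded on $\R$ is
\begin{equation}\label{second}
\E X^2=\tfrac12(1-P).
\end{equation}

\emph{Step 1: a three-point inequality.} For $0<\epsilon\leq1$, let
$$g(\xi)=\tfrac12\log(\xi^2+\epsilon^2),\qquad b_\epsilon=g'*\mu_\lambda,\qquad \mathcal G_\epsilon=\E g([X]).$$
Applying \eqref{dyson} in each variable, we get
\begin{equation}\label{Geps}
\frac{d\mathcal G_\epsilon}{d\lambda}+\E\frac{[X]^2}{[X]^2+\epsilon^2}=\mathcal D_\epsilon+\int b_\epsilon'\,d(\hat\mu_\lambda-\varpi_\lambda).
\end{equation}
Here, for three independent copies $X_1,X_2,X_3$,
$$\mathcal D_\epsilon=\E\Big(\one_{\{X_1\neq X_2\}}\frac{g'(X_1-X_3)-g'(X_2-X_3)}{X_1-X_2}\Big).$$
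Put $Q=\prod_{i<l}((X_i-X_l)^2+\epsilon^2)$ and $\Sigma=\frac12\sum_{i<l}(X_i-X_l)^2$. We use
$$\frac{g'(a)-g'(b)}{a-b}=\frac{\epsilon^2-ab}{(a^2+\epsilon^2)(b^2+\epsilon^2)}.$$
It shows that the cyclic sum of the integrand of $\mathcal D_\epsilon$ equals $(3\epsilon^4+\epsilon^2\Sigma)/Q$ if the three points are distinct. The sum equals $(2\epsilon^4+2\epsilon^2\Sigma)/Q$ if exactly two points coincide, and $0$ if all three do. In every case, the cyclic sum of $g'(X_1-X_2)g'(X_1-X_3)$ equals $\epsilon^2\Sigma/Q$.

Let $\cT_\epsilon$ be the probability that $\{X_1,X_2,X_3\}$ has diameter in $(0,\epsilon]$. The identities above give
\begin{equation}\label{Deps}
\mathcal D_\epsilon\geq\E\,b_\epsilon(X)^2+c\,\epsilon^{-2}\cT_\epsilon .
\end{equation}
By placing the third label between the other two, we also see that
\begin{equation}\label{between}
\E\big(|[q]|\,\one_{\{0<|[X]|\leq\epsilon\}}\big)\leq\cT_\epsilon,\qquad\text{and hence}\qquad \PP(0<|[X]|\leq\epsilon)\leq3\sqrt{\cT_\epsilon}.
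\end{equation}

\emph{Step 2: $\varpi_\lambda=\hat\mu_\lambda$, and a uniform bound.} Let $I$ be a bounded interval. We have $|\mathcal G_\epsilon|\lesssim\log(2/\epsilon)$. Also $|\epsilon^2b_\epsilon'|\leq1$, and $\epsilon^2b_\epsilon'(a)\to\mu_\lambda(\{a\})$ as $\epsilon\to0$. Multiply \eqref{Geps} by $\epsilon^2$, integrate over $I$, and use $\mathcal D_\epsilon\geq0$. In the limit,
$$\int_I\int\mu_\lambda(\{a\})\,d(\hat\mu_\lambda-\varpi_\lambda)(a)\,d\lambda\leq0 .$$
By \eqref{constraint}, $\varpi_\lambda=\hat\mu_\lambda$ and $\PP([X]=0)=P$ for a.e. $\lambda$.

Now \eqref{Geps} and \eqref{Deps} give $\int_I\cT_\epsilon\,d\lambda\leq C_I\epsilon^2\log(2/\epsilon)$. By \eqref{between}, the function
$$\E\big(\one_{\{[X]\neq0\}}\log^-|[X]|\big)=\int_0^1\PP(0<|[X]|\leq\epsilon)\frac{d\epsilon}\epsilon$$
is integrable on $I$. So for a.e. $\lambda$ we have $\mathcal G_\epsilon(\lambda)=P\log\epsilon+O_\lambda(1)$ as $\epsilon\to0$. Integrate \eqref{Geps} between two such times. The divergent terms cancel, because $P$ is constant. We obtain, for every bounded $I$,
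\begin{equation}\label{unif}
\sup_{0<\epsilon\leq1}\int_I\Big(\E\,b_\epsilon(X)^2+\epsilon^{-2}\cT_\epsilon\Big)d\lambda<\infty .
\end{equation}

\emph{Step 3: the velocity.} Let $b$ be a weak limit of $b_\epsilon$ in $L^2(\mu_\lambda d\lambda)$, locally in $\lambda$. For every square integrable function $Y$ of $q$,
\begin{equation}\label{Yb}
\E\big(Yb_\epsilon(X)\big)=\frac12\E\frac{[Y][X]}{[X]^2+\epsilon^2}.
\end{equation}
Take $Y=\phi'(X)$ and let $\epsilon\to0$. Since $\varpi_\lambda=\hat\mu_\lambda$, we find that \eqref{dyson} is the continuity equation with velocity $b-X\in L^2(\mu_\lambda d\lambda)$.

By \cite[Theorem 8.3.1]{AGS}, a weakly continuous solution of such an equation is an absolutely continuous curve for $W_2$, with metric speed at most the $L^2(\mu_\lambda)$ norm of the velocity. On the line, $W_2$ is the $L^2$ distance between quantile functions. Thus $X\in H^1_{\rm loc}(\R;L^2(0,1))$. Differentiating $\E\phi(X)$ and using density, we find for a.e. $\lambda$ that
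\begin{equation}\label{vel}
\E(Y\p_\lambda X)=\E\big(Y(b(X)-X)\big)\qquad\text{whenever $Y\in L^2$ is a function of $X$.}
\end{equation}

\emph{Step 4: atoms neither gain nor lose mass.} For a.e. $(q,q^*)$, the function $\lambda\mapsto D=|[X]|$ is absolutely continuous. Suppose that it vanishes somewhere on $I$, but not identically. Then for all small $\epsilon$,
$$\int_I\one_{\{0<D\leq\epsilon\}}|\p_\lambda D|\,d\lambda\geq\epsilon .$$
On the other hand, by \eqref{between} and the Cauchy--Schwarz inequality,
$$\frac1\epsilon\,\E\Big(|[q]|\int_I\one_{\{0<D\leq\epsilon\}}|\p_\lambda D|\,d\lambda\Big)
\leq\Big(\int_I\frac{\cT_\epsilon}{\epsilon^2}\,d\lambda\Big)^{1/2}\Big(\E\int_I\one_{\{0<D\leq\epsilon\}}|\p_\lambda D|^2d\lambda\Big)^{1/2}.$$
The right-hand side tends to $0$, by \eqref{unif} and dominated convergence. By Fatou's lemma, the pairs in question form a null set. So, up to null sets, $\mathcal N=\{(q,q^*):[X]\neq0\}$ does not depend on $\lambda$. Its measure is $1-P$.

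\emph{Step 5: stationarity.} Fix $\lambda_0$ and put $Y(\lambda,q)=X(\lambda+\lambda_0,q)$. By Step 4, each of $X(\lambda,\cdot)$ and $Y(\lambda,\cdot)$ is a function of the other. Both are nondecreasing in $q$, so $[X][Y]\geq0$. Monotone convergence in \eqref{Yb} gives $\E(Yb(X))=\frac12\E(\one_{\mathcal N}[Y]/[X])$ for a.e. $\lambda$. The same holds with $X$ and $Y$ exchanged. By \eqref{vel},
$$\frac d{d\lambda}\E(XY)=\frac12\E\Big(\one_{\mathcal N}\Big(\frac{[Y]}{[X]}+\frac{[X]}{[Y]}\Big)\Big)-2\E(XY)\geq1-P-2\E(XY).$$
Since $\E(XY)$ is bounded on $\R$, it is at least $\frac12(1-P)$. Together with \eqref{second}, this forces $X=Y$. Hence $\mu_\lambda=\rho$ is constant. Equation \eqref{dyson} now gives \eqref{balance}, for all smooth $\phi$ with bounded derivative.

\emph{Step 6: the formula.} Write $\rho=\sum p_i\delta_{a_i}+\rho_c$, where $\rho_c$ has no atoms. By Step 2, $\sum p_i^2=P$. By \eqref{unif},
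$$\int\rho_c([a,a+\epsilon])^3\,da\leq\epsilon\cT_\epsilon\leq C\epsilon^3 ,$$
so $\rho_c$ has a density in $L^3$. For ${\rm Im}\,\zeta>0$, put $G(\zeta)=\int(\zeta-X)^{-1}d\rho$. The choice $\phi(X)=(\zeta-X)^{-1}$ in \eqref{balance} gives
\begin{equation}\label{quad}
\big(G(\zeta)-\zeta\big)^2=\zeta^2-2+\sum_i\frac{p_i^2}{(\zeta-a_i)^2}.
\end{equation}
The series $\sum p_i^2(X-a_i)^{-2}$ converges for a.e. real $X$. Indeed, a.e. $X$ lies in only finitely many of the intervals $|X-a_i|\leq p_i$, and the integral of the $i$th term outside its interval is $2p_i$. So we may let $\zeta=X+i\epsilon\to X$ in \eqref{quad}, and the limit of the right-hand side is real. The density of $\rho_c$ is $-\frac1\pi{\rm Im}\,G(X+i0)$ almost everywhere, and \eqref{profile} follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Let $t_n\to\infty$, and let $S_n$ be the corresponding values of $s$. By Propositions \ref{prop:limit} and \ref{prop:liou}, the laws of $X$ at the times $S_n$ converge weakly along a subsequence. The limit $\rho$ satisfies \eqref{profile} and \eqref{balance}. Its second moment is $\frac12(1-P)$, which equals $\lim\E X^2$ by Proposition \ref{prop:mono}. Hence the convergence holds in $W_2$. Since $R/L(t)\to1$, the measures $\rho_{t_n}$ have the same limit, and $\E x^2/(t^2\log t)\to1-P$. If $P=0$, the only possible limit is $\sigma$. This proves (1).

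For (2), note that an interval $[t,2t]$ meets a bounded number of the intervals $J_j$, and that $dt/ds=R$ varies by a factor $2$ on each. So it suffices to prove convergence in the mean. We have $\E(y-x/t)^2\lesssim k+s^{-2}$, so the second term in (2) is handled by \eqref{ksmall}.

Let $P_\alpha(s)=\PP(|[x]|\leq R^\alpha)$ for $0<\alpha<1$. Every limit $\rho$ gives mass $P$ to the diagonal, so $\limsup_{s\to\infty}P_\alpha\leq P$. On the other hand, $\int_0^1P_\alpha\,d\alpha=\E\chi\to P$ in the mean. Therefore $\int_0^1|P_\alpha-P|\,d\alpha\to0$ in the mean. Since $P_\alpha$ is monotone in $\alpha$, it follows that $P_\alpha\to P$ in the mean for each $\alpha$. Finally, $\log R/\log t\to1$, and $\PP(|[y]|>t^{\alpha/2})\to0$ by \eqref{mom}. So we may replace $R^\alpha$ by $t^\alpha$ and $[x]$ by $[z]$. This proves (2). \qed

\end{document}
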